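\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VR}{{\rm V}_{\rm R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\emph{#1}}\par\nopagebreak\smallskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{que}{Question}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[The filling of least renormalized volume]{The filling of least Renormalized Volume for a random surface and its mirror image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Weil--Petersson random Riemann surface of large genus. We find the convex co-compact hyperbolic $3$-manifold of least renormalized volume among all those, of any topology, whose conformal boundary is $X$ together with its mirror image. With probability tending to $1$ it is unique, and it is obtained from the Fuchsian manifold by compressing exactly the closed geodesics of $X$ that are shorter than $2\pi$. Up to an error tending to zero, each of these geodesics contributes $\pi\ell/2-2\pi^3/\ell$ to the volume, where $\ell$ is its length. This settles, for typical surfaces of large genus, a comparison between fillings proposed by Maldacena.
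\end{abstract}

\maketitle

\section{Introduction}

In the AdS/CFT correspondence the renormalized volume $\VR$ serves as the action of a hyperbolic $3$-manifold, and the manifold of least $\VR$ with a given conformal boundary is expected to dominate the sum over geometries. If the boundary is a Riemann surface $X$ together with its mirror image $\bar X$, one candidate is the Fuchsian manifold (the wormhole of \cite{MM}), for which $\VR=0$. Maldacena asked whether a pair of Schottky manifolds always does better. Vargas Pallete \cite{VP} proved that it does when $X$ has $g-1$ suitable curves of small extremal length, and Cremaschi, Giovannini and Schlenker \cite{CGS} proved it when $X$ has sufficiently short geodesics. The general question appears as open in \cite[Question 3.7]{Sch25}. In the other direction, $\VR\geq0$ whenever the boundary is incompressible \cite{BBB}, and particular families of manifolds have been compared in the physics literature \cite{Yin,MRW}. Here we minimize over all topologies at once, for typical $X$ of large genus. The winner is never a pair of Schottky manifolds. It is the Fuchsian manifold, modified along the geodesics shorter than $2\pi$.

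Section \ref{sec:back} sets up the problem and states the result. Section \ref{sec:prel} expresses $\VR$ through the cut locus of the Epstein foliation, bounds it from below by the number of compressing disks, and collects the properties of random surfaces that we need. In Section \ref{sec:bounds} we show that a filling of bounded volume is a product away from a few short geodesics, and then we compute the contribution of each geodesic.

\section{Background}\label{sec:back}

Let $Y$ be a closed Riemann surface whose components have genus at least $2$.

\begin{defi}
A \emph{filling} of $Y$ is an oriented convex co-compact hyperbolic $3$-manifold $M$, possibly disconnected but with no closed component, together with a conformal identification of $\partial_\infty M$ with $Y$.
\end{defi}

By the work of Ahlfors, Bers and Marden \cite{Mar}, a filling is determined by its topology and the isotopy class of this identification, and it can be deformed to realize any point in the Teichm\"uller space of its boundary. The hyperbolic metric of $Y$ determines an exhaustion of $M$ by convex sets $N_t$ with equidistant boundaries \cite{Ep}. Following \cite{KS,Sch13}, for large $t$ we put
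\[
\VR(M)=\vol(N_t)-\frac12\int_{\partial N_t}H\,da+\pi t\chi(Y),
\]
where $H$ is the mean of the principal curvatures.

\medskip\noindent\textbf{Examples:} Let $Y=X\sqcup\bar X$, where $X$ is connected of genus $g$.
\begin{enumerate}
\item The Fuchsian filling is the product $X\times[0,1]$. It has $\VR=0$.
\item Any filling of $X$, such as a Schottky manifold, gives a disconnected filling of $Y$ when it is taken together with its mirror image.
\item Let $\Gamma\subset X$ be a union of disjoint simple closed geodesics with connected complement. A filling is a \emph{surgery along $\Gamma$} if it arises from $X\times[0,1]$ by Dehn surgery on $\Gamma\times\{\frac12\}$. If the new meridians are parallel to $\Gamma$ in $X\times\{\frac12\}$, the result is $Z\times[0,1]$ with $|\Gamma|$ one-handles attached on each side, where $Z$ is $X$ compressed along $\Gamma$. When $Z$ has genus at least $2$ this is a filling, which we denote by $M_\Gamma$. Thus $M_\emptyset$ is Fuchsian.
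\end{enumerate}

Maldacena's question, as recorded in \cite{VP}, compares the first two examples. The problem behind it is the following.

\begin{que}
Which filling of $X\sqcup\bar X$ has the least renormalized volume?
\end{que}

We give moduli space its Weil--Petersson probability measure. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a random surface of genus $g$, and let $\Gamma$ be the set of its primitive closed geodesics of length less than $2\pi$.
\begin{enumerate}
\item With probability tending to $1$ as $g\to\infty$, the manifold $M_\Gamma$ is defined, and every other filling of $X\sqcup\bar X$ has strictly larger renormalized volume.
\item In probability,
\[
\VR(M_\Gamma)-\sum_{\gamma\in\Gamma}\Big(\frac{\pi\ell(\gamma)}2-\frac{2\pi^3}{\ell(\gamma)}\Big)\longrightarrow0 .
\]
\item For all $A,\eta>0$ there is $L$ such that, for large $g$ and with probability at least $1-\eta$, every filling of $X\sqcup\bar X$ with $\VR\leq A$ is a surgery along a multicurve of length at most $L$.
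\end{enumerate}
\end{theorem}

\noindent\textbf{Remark:} The lengths of the primitive closed geodesics converge to a Poisson process of intensity $t^{-1}(\cosh t-1)\,dt$ \cite{MP}. So the least renormalized volume converges in law to an explicit Poisson sum. The expected number of compressed geodesics in the limit is
\[
\Lambda_0=\int_0^{2\pi}\frac{\cosh t-1}{t}\,dt\approx51.3,
\]
and the probability that the Fuchsian filling wins tends to $e^{-\Lambda_0}$. Since surgeries are connected, (3) also shows that the infimum of $\VR$ over fillings of $X$ alone tends to $+\infty$ in probability. In particular Maldacena's question has a negative answer.

\medskip
The number $2\pi$ has a familiar meaning. The two annular covers associated with $\gamma$, one in $X$ and one in $\bar X$, glue to a rectangular torus with sides $\ell(\gamma)$ and $2\pi$. The theorem says that the shorter side bounds a disk, which is the transition of Hawking and Page \cite{HP}. The term $-\pi^3/\ell$ for each compressible curve is known from pinching limits \cite{SW,CGS}.

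\section{Preliminary results}\label{sec:prel}

Fix $0<\epsilon<\frac12$. In this section every compressible geodesic of $Y=\partial_\infty M$ has length at least $\epsilon$, and $c,C$ denote positive constants depending only on $\epsilon$. Let $\rho$ be the hyperbolic metric on $Y$ and on the domain of discontinuity $\Omega$. Let $\phi$ be the Schwarzian derivative of the developing maps $f\colon\HH^2\to\Omega$, and $|\phi|$ its pointwise norm. Metric balls are taken in the universal cover.

For $p\in\HH^3$ let $v_p$ be the visual metric of curvature $1$, and put $b_z(p)=\log(v_p(z)/\rho(z))$ for $z\in\Omega$. This is a Busemann function of $p$. The points $p$ for which $z$ is a critical point of $w\mapsto b_w(p)$ form a geodesic $p_z(t)$ ending at $z$, parametrized so that $b_z(p_z(t))=t$. We call it the \emph{ray} of $z$. We use three known facts.
\begin{itemize}
\item (Kra--Maskit; see \cite[\S2.4]{BBB}) $|\phi|\leq B:=\frac32\coth^2(\epsilon/4)$.
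\item (Epstein \cite{Ep}; see \cite[\S2.1]{BBB}) The map $(z,t)\mapsto p_z(t)$ has Jacobian $j=\cosh^2t-|\phi|^2e^{-2t}$. For $t>t_1:=\frac12\log(1+2B)$ the points $p_z(t)$ form the boundary of the convex set $N_t$.
\item (\cite{KS,Sch13}) On Teichm\"uller space, $d\VR(\mu)$ is a fixed nonzero multiple of $\operatorname{Re}\int_Y\phi\mu$.
\end{itemize}

Put $h(p)=\max_z b_z(p)$, and call the maximizing points the \emph{feet} of $p$. The function $h$ is $1$-Lipschitz and descends to $M$. If $z$ is a foot of $p_z(t)$, then at all later times it is the only foot, and a nondegenerate maximum. Let $-\tau(z)$ be the least time at which $z$ is a foot, and call $p_z(-\tau(z))$ the \emph{cut point} of $z$. By convexity $\tau\geq-t_1$. We write $\tau_-=\max(-\tau,0)$.

The first lemma is a cut locus version of the formula in \cite{BBB} that relates $\VR$ to the volume enclosed by the Epstein surface.

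\begin{lem}\label{lem:formula}
\[
\VR(M)=\int_Y\Big(\int_{-\tau}^0j\,dt-\frac{|\phi|^2}2\Big)dA
=\vol\{h<0\}-\int_Y\int_0^{\tau_-}j\,dt\,dA-\frac12\|\phi\|_2^2 .
\]
\end{lem}

\begin{proof}
The rays, stopped at their cut points, sweep out almost every point of $M$ exactly once. So $\vol(N_T)=\int_Y\int_{-\tau}^Tj$. We also have $\int H\,da=\frac12\int_Y\partial_tj$ and $\pi\chi(Y)=-\frac12\area(Y)$. It remains to note that $\int_0^Tj\,dt-\frac14\partial_tj(T)-\frac T2=-\frac12|\phi|^2$.
\end{proof}

Define the \emph{defect} $\DD$ and a function $K$ on $Y$ by
\[
\DD=\int_Y\big(|\phi|^2+\min(|\tau|,1)\big)dA,\qquad
K(z)=\int_{\HH^2}|\phi|^2(w)\,e^{-2d(z,w)}dA(w).
\]
Since the kernel is symmetric and integrable, $\int_YK\leq C\|\phi\|_2^2$. The two Epstein surfaces of a Jordan curve do not cross \cite{BBVW}. The next lemma bounds the failure of the analogous statement in the presence of compressing disks.

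\begin{lem}\label{lem:overlap}
There is $C_0$ with the following property. Let $\mathcal O$ be the set of $p\in M$ with a foot $z'$ such that $0<h(p)\leq\min(C_0K(z'),2t_1)$. For measurable $F\subset Y$, let $\mathcal O_F$ consist of the points of $\mathcal O$ that lie on a ray from $F$ at a positive time. Then
\begin{equation}\label{eq:local}
\int_F\tau_-\leq C\int_FK+C\vol(\mathcal O_F),\qquad
\vol\{p\in\mathcal O:\ z'\in F\}\leq C\int_FK .
\end{equation}
Consequently there are constants $C_1,C_2>0$ with
\begin{equation}\label{eq:defect}
0\leq\DD\leq C_1\VR(M)+C_2\|\phi\|_2^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal B=\{|\phi|>\frac12\}\subset\HH^2$. Along a unit speed geodesic, $f$ is a ratio of solutions of $y''=(\frac14-\frac12\phi)y$, and $e^{-b_z(p)}=|y_1|^2+|y_2|^2$ for two independent solutions. Outside $\mathcal B$ we have $(|y|^2)''\geq2|y'|^2$. Hence, as in Nehari's univalence criterion,
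\begin{equation}\label{eq:nehari}
\parbox{0.8\textwidth}{along a geodesic segment that avoids $\mathcal B$, the map $f$ is injective and $z\mapsto b_z(p)$ has at most one critical point.}
\end{equation}
Let $Y_0$ be the set of points at distance at least a large constant from $\mathcal B$. For $z\in Y_0$ let $D(z)$ be the star-shaped domain swept out by the segments from $z$ that stay more than $1$ away from $\mathcal B$. Each side of a hyperbolic triangle lies within $1$ of the other two. So \eqref{eq:nehari} shows that $f$ is injective on $D(z)$. It also shows that $D(z)$ and $D(z')$ have disjoint images in $\Omega$ if $z\neq z'$ are critical points for the same $p$.

Put $u(z)=\log(\rho_{D(z)}(z)/\rho(z))$. Lavrentiev's inequality \cite{Gol} says that the conformal radii of disjoint simply connected domains at $z$ and $z'$ have product at most $|z-z'|^2$. Since $v_p(z)v_p(z')|z-z'|^2\leq4$, we get for such critical points
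\begin{equation}\label{eq:lav}
b_z(p)+b_{z'}(p)\leq u(z)+u(z').
\end{equation}

To estimate $u$, put $z$ at the center of the unit disk and take a maximal $1$-separated set $\{w_i\}\subset\mathcal B$. The complement of $D(z)$ is covered by Euclidean disks of radii $r_i=Ce^{-d(z,w_i)}$ centered on the unit circle. Now $u(z)$ is the integral of $-\log|\zeta|$ against the harmonic measure of $D(z)$. On the $i$-th disk both the harmonic measure and the integrand are $O(r_i)$. So $u(z)\leq C\sum r_i^2$. By the mean value inequality, $|\phi|^2$ has integral at least $c$ on each $B(w_i,\frac12)$. We can therefore choose $C_0$ so that $u\leq C_0K$ on $Y_0$ and $C_0K\geq2t_1$ elsewhere.

Suppose that $C_0K(z)<t<\tau_-(z)$, so that $z\in Y_0$. The point $p=p_z(t)$ has a foot $z'\neq z$, and $t<h(p)\leq2t_1$. If $z'\in Y_0$, then \eqref{eq:lav} gives $h(p)\leq u(z')$. In either case $p\in\mathcal O$. On these pairs $(z,t)$ the Jacobian is at least $\frac34$. The multiplicity is bounded, because the sets $f(B(z,1))$ belonging to a given $p$ are disjoint and each has $v_p$-area at least $c$. This proves the first inequality in \eqref{eq:local}. The second holds because $j$ is bounded for $0\leq t\leq2t_1$.

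Taking $F=Y$ gives $\int\tau_-\leq C\|\phi\|_2^2$. Where $|\phi|\leq\frac12$ we have $j\geq\frac12$ at all times, and elsewhere $1\leq4|\phi|^2$. So $\int_{\tau>0}\min(\tau,1)\leq2\vol\{h<0\}+4\|\phi\|_2^2$, and \eqref{eq:defect} follows from Lemma \ref{lem:formula}.
\end{proof}

We will pass to limits by means of the following observation.

\begin{lem}\label{lem:kernel}
Suppose that developing maps of a sequence of fillings converge to the universal covering of a round disk or round annulus $W$. Let $z_n\in\Omega_n$ converge to $z$, with $b_{z_n}(p)$ bounded below for a fixed $p$. Then $z\notin\partial W$. If $z$ lies in a complementary disk $D$ of $\overline W$, then $\liminf\rho_n(z_n)\geq\rho_D(z)$. If $\rho_n(z_n)\to\rho_D(z)$, then $\rho_n\to\rho_D$ smoothly on $D$.
\end{lem}

In particular, a limiting horoball $\{b_z>0\}$ based in $D$ lies in the half-space over $D$.

\begin{proof}
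Every point of $\partial W$ is a limit of points outside $\Omega_n$, since otherwise $\rho_W$ would be bounded near it. So the developing maps centered at $z_n$ form a normal family. Their limits are nonconstant and, by Hurwitz's theorem, omit $\partial W$. Now apply the Schwarz lemma and its case of equality.
\end{proof}

\begin{lem}\label{lem:good}
Given $R,\theta>0$ there are $R',\theta'>0$ with the following property. If the integrand of $\DD$ has integral at most $\theta'$ over $B(z,R')$, then the cut point of each $w\in B(z,R)$ has exactly two feet, $w$ and $Jw$. On $B(z,R)$ we have $|\tau|\leq\theta$, and $J$ is $\theta$-close in $C^1$ to an orientation-reversing isometry.
\end{lem}

\begin{proof}
Consider a sequence in which the integrals over $B(z_n,n)$ tend to zero. Then $\phi\to0$, so we may assume that the developing maps converge to the identity of a disk $W$, which bounds a plane $\Pi$. Choose points $w_n$ converging in $W$ with $\tau(w_n)\to0$. Their cut points converge to a point of $\Pi$, for which the limit of $w_n$ is the unique and nondegenerate maximum in $W$. So each of these cut points has a second foot, whose limit is not in $W$. By Lemma \ref{lem:kernel} the limit lies in the complementary disk $D$, and $\rho_n\to\rho_D$. Applying that lemma again, we see that near $\Pi$ the function $h$ is the maximum of two smooth functions, which converge to the two signed distances from $\Pi$. The implicit function theorem finishes the proof.
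\end{proof}

Next we replace the gradient flow of \cite{BBB} by a minimization in which compressible curves are prevented from pinching. (A different way of controlling them is the adapted volume of \cite{CG}.) Write the annular cover of a geodesic $\gamma$ of length $\ell$ as
\[
A_\ell=\{w=x+iy:\ 0<y<\pi\}/\ell\mathbb Z,\qquad \rho=|dw|/\sin y .
\]
By Gardiner's formula \cite{Gar}, $d\ell_\gamma(\mu)$ is a fixed nonzero multiple of $\operatorname{Re}\int_{A_\ell}\mu\,dx\,dy$. Equivalently, $d\ell_\gamma$ is represented by a multiple of the push-forward $\Theta_\gamma$ of $dw^2$. Let $r(M)$ be the largest number of disjoint, pairwise non-isotopic, essential curves in $\partial M$ that bound disks in $M$. Let $d_T$ be the Teichm\"uller distance.

\begin{lem}\label{lem:descent}
Let $\KK$ be the subset of Teichm\"uller space where $\ell_\gamma\geq a_\gamma$ for every compressible $\gamma$. Here $a_\gamma\geq\epsilon$, with equality for all but finitely many $\gamma$. For $Y\in\KK$ and $\lambda>0$, the function $\VR+\lambda\,d_T(Y,\cdot)$ has a minimum $Y_\lambda$ on $\KK$. Call $\gamma$ \emph{active} if $\ell_\gamma=a_\gamma$ at $Y_\lambda$, and suppose that the active curves have disjoint embedded collars of width $1$. Then at $Y_\lambda$:
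\begin{enumerate}
\item[(a)] $\|\phi\|_1\leq C\big(\lambda+\sum_{\gamma\ \rm active}\ell_\gamma\big)$;
\item[(b)] $\phi$ is within $C\lambda$, in $L^1$, of a real linear combination of the $\Theta_\gamma$ with $\gamma$ active.
\end{enumerate}
Moreover $\VR\geq-Cr(M)$ on $\KK$.
\end{lem}

\begin{proof}
By \eqref{eq:defect}, $\VR\geq-C\area(Y)$ on $\KK$, so the minimum exists. At the minimum, $d\VR(\mu)\geq-\lambda\|\mu\|_\infty$ for every $\mu$ that increases all the active lengths. A collar of width $1$ contains more than half of the flat area of $A_\ell$. So if $|\mu|\leq1$ and $\mu=\pm\, d\bar w/dw$ on each active collar, with the appropriate sign, then $\mu$ increases all active lengths. Outside the collars choose $\mu$ of modulus $1$ so as to make $d\VR(\mu)$ as negative as possible. Since $|\phi|\leq B$, this gives (a). The inequality for $d\VR$ extends by continuity to the closed cone where all active $d\ell_\gamma$ are nonnegative, and (b) follows by duality.

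For the last claim take every $a_\gamma=\epsilon$. The collar lemma supplies the collars, and at most $r(M)$ curves are active. By (a) and \eqref{eq:defect}, $\VR(Y)\geq\VR(Y_\lambda)\geq-C(\lambda+r(M))$. Let $\lambda\to0$.
\end{proof}

Our local model for a compressible geodesic is the following. Put $\alpha=2\pi/\ell$, and develop $A_\ell$ by $e^{-i\alpha w}$ onto the round annulus $W=\{1<|z|<e^{\alpha\pi}\}$. Define $h$ and $\tau$ using $W$ and all its images under repeated reflection in the boundary circles. The rays from $W$ sweep out the \emph{slab} between the two planes spanned by $\partial W$.

\begin{lem}\label{lem:model}
In this model
\[
\int_{A_\ell}\Big(\int_{-\tau}^0j\,dt-\frac{|\phi|^2}2\Big)dA=E(\ell):=\frac{\pi\ell}4-\frac{\pi^3}{\ell}.
\]
\end{lem}

\begin{proof}
Put $\beta=1+\alpha^2$. Then $|\phi|=\frac\beta2\sin^2y$, and so $\frac12\int|\phi|^2=\pi^2\beta^2/8\alpha$.

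Use cylindrical coordinates $(r,s,\vartheta)$ about the geodesic from $0$ to $\infty$, with $s$ measured along it and $r$ allowed to be negative. The volume form has the primitive $\omega=\frac12\sinh^2r\,ds\wedge d\vartheta$, which is bounded and vanishes on the faces of the slab. Near an end of $A_\ell$, say as $y\to0$, the rays stop on a face after a time $O(y^2)$, while the circles $y=\text{const}$ have length $O(1/y)$. So by Stokes' theorem $\int\!\int_{-\tau}^0j$ is the integral of $\omega$ over the surface $z\mapsto p_z(0)$.

The conditions that $b_z=0$ and that $z$ is critical read
\[
\cosh r\cosh(\alpha y-s)-\sinh r=\alpha\sin y,\qquad \cosh r\sinh(\alpha y-s)=\cos y .
\]
Solving them gives
\[
\sinh r=\frac{2-\beta\sin^2y}{2\alpha\sin y},\qquad
\cosh^2r\,\frac{ds}{dy}=\frac{\beta(2+\beta\sin^2y)}{4\alpha}.
\]
As $s$ runs from $0$ to $\alpha\pi$, the integral of $\omega$ is
\[
\pi\int\sinh^2r\,ds=\frac{\pi^2}\alpha\Big(\frac\beta2+\frac{\beta^2}8-\alpha^2\Big).
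\]
Subtracting $\pi^2\beta^2/8\alpha$ leaves $\pi^2(1-\alpha^2)/2\alpha=E(\ell)$.
\end{proof}

We turn to random surfaces. A sequence of surfaces $X$ with $g\to\infty$ is \emph{typical} if it satisfies the following conditions for some positive $\epsilon,\theta_0,R_0$.
\begin{enumerate}
\item[(R1)] The systole is at least $\epsilon$, and no primitive closed geodesic has length within $\epsilon$ of $2\pi$. For each $L$ the number of primitive closed geodesics of length at most $L$ is bounded. For large $g$ they are simple, and they have disjoint embedded collars whose widths tend to infinity.
\item[(R2)] The Cheeger constant is bounded below.
\item[(R3)] Connected geodesic subsurfaces $U$ with connected complement and $1\leq|\chi(U)|=o(g)$ satisfy $\ell(\partial U)/|\chi(U)|\to\infty$.
\item[(R4)] There is no set $S\subset X$ of area at least $(1-\theta_0)\area(X)$ with an injective, locally $2$-bi-Lipschitz map $\sigma$, from the $1$-neighborhood of $S$ to $X$, that moves every point of $S$ by at least $R_0$.
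\end{enumerate}
By (R1) and (R2), the union of the geodesics of length at most $L$ has connected complement for large $g$.

\begin{lem}\label{lem:random}
For each $\eta>0$ there are subsets of moduli space, of probability at least $1-\eta$ for large $g$, such that every sequence chosen from them is typical.
\end{lem}

\begin{proof}
Condition (R1) follows from \cite{MP,MT}, and (R2) from \cite{Mir}.

For (R3), put $v(m)=(4\pi^2)^m(m-1)!/\sqrt m$. The Weil--Petersson volumes satisfy $V_g\asymp v(2g-2)$ by \cite{MZ}. By \cite[Lemma 3.2]{Mir},
\[
V_{a,k+1}\leq C(2a-2+k)V_{a,k},\qquad V_{a,k}(x)\leq e^{\sum x_i/2}V_{a,k}.
\]
Hence $V_{a,k}\leq C^kv(2a-2+k)$ for $k\geq1$. Consider subsurfaces as in (R3) with $|\chi|=m\leq g-1$ and boundary length at most $\Lambda m$. They have at most $m+2$ boundary curves and at most $m+2$ topological types. By Mirzakhani's integration formula their expected number is at most
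\[
C^me^{2\Lambda m}\,\frac{v(m)v(2g-2-m)}{v(2g-2)}\leq\Big(\frac{Ce^{2\Lambda}m}g\Big)^m .
\]
The sum over $1\leq m\leq c(\Lambda)g$ tends to zero. Letting $\Lambda\to\infty$ slowly gives (R3).

For (R4) we use a counting argument in the spirit of \cite{GPY}. First, a Teichm\"uller ball of fixed radius has Weil--Petersson volume at most $e^{Cg}$. To see this, use the Bers embedding based at its center, and let $\mathbf B$ be the unit ball of the supremum norm. Teichm\"uller space lies in $\frac32\mathbf B$, and by \cite{Ahl,DE} it contains a translate of $c\mathbf B$ about each point of our ball. The Teichm\"uller metric is the Kobayashi metric, and the Weil--Petersson norm is at most $C\sqrt g$ times the Teichm\"uller norm. So at these points the vectors of $\mathbf B$ have Weil--Petersson norm at most $C\sqrt g$. The volume is thus at most $(C\sqrt g)^{6g-6}$ times that of the Euclidean unit ball of dimension $6g-6$, as claimed.

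Now $V_g\geq g^{2g}e^{-Cg}$, and the combinatorial type of a triangulation of bounded geometry determines $X$ up to bounded Teichm\"uller distance. It is therefore enough to triangulate all surfaces that satisfy (R1) and violate (R4) using at most $C^gg^{(2-c)g}$ types.

Take a triangulation of bounded geometry whose edges are much shorter than $\epsilon$. From its dual graph remove the edges that cross a spanning tree. The result has $O(g)$ edges and Euler characteristic $1-2g$, and all its cycles are essential. Delete the edges farther than $\frac12$ from $S$. For a constant $L$ to be chosen last, delete the boundedly many edges on cycles with fewer than $L$ edges. Then repeatedly delete leaves, circle components, and chains of bivalent vertices longer than a large constant. Each deleted chain raises $\chi$ by at most one. If $\theta_0$ is small, what remains is a cubic graph $G$ with $\chi(G)\leq-g$, with edges of bounded length and girth at least $cL$.

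Say that two edges \emph{conflict} if one comes within $\epsilon$ of the image of the other under $\sigma$. An edge conflicts with boundedly many others, all at distance at least $R_0-C$.

Let $q$ be a large power of $2$. The Voronoi cells of a maximal set of vertices at mutual distances greater than $2\log_2q$ are trees, with at least $q$ vertices and diameter $O(\log q)$. Cut them into subtrees with between $q$ and $4q$ vertices. Let $m$ be the number of subtrees, and choose a center in each. An edge joining two subtrees extends to a path of length $O(\log q)$ between their centers, which we call a \emph{link}. There are between $mq/2$ and $Cmq$ links, and each edge of $G$ lies on $O(q)$ of them. So $O(mq^2\log q)$ pairs of links conflict, and if $R_0$ is large each such pair involves four distinct subtrees.

Keep each subtree independently with probability $4/q$, keep the links between kept subtrees, and discard one link from each conflicting pair. The expected excess of links over subtrees is at least
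\[
8m/q-4m/q-O(mq^{-2}\log q)\geq m/q .
\]
Thus $G$ has a subgraph $H$ with $\chi(H)\leq-cg$ that stays $\epsilon$ away from $\sigma(H)$, where $c$ does not depend on $L$. Discard its tree components. Every boundary curve of a neighborhood of $H\cup\sigma(H)$ then has at least $cL$ edges. For large $L$ there are consequently at most $|\chi(H)|/2$ complementary regions. By deleting at most that many edges of $H$, together with their images, we make the complement connected.

A small isotopy puts $H\cup\sigma(H)$ in the $1$-skeleton of a finer triangulation of bounded geometry. Extend a maximal forest of $H$, together with its image, to a spanning tree. Choose a dual spanning tree that avoids this tree and $H\cup\sigma(H)$. There remain $2g$ edges. The triangulation is determined by planar data, with $C^g$ possibilities, and by a matching of the $4g$ remaining half-edges. The correspondence between the two forests can be specified in $C^g(Cg)^{b_0(H)}$ ways. Given this, the matching on $\sigma(H)$ is a copy of the matching on $H$. So there are at most $(4g)^{2g-b_1(H)}$ matchings, and at most $C^gg^{2g+\chi(H)}$ triangulations.
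\end{proof}

\section{Bounds on $\VR$}\label{sec:bounds}

We prove Theorem \ref{thm:main} in five steps. Fix a typical sequence $X$, put $Y=X\sqcup\bar X$, and let $M$ be fillings of $Y$ with $\VR(M)\leq A$. We suppress the index of the sequence and pass to subsequences freely. Constants may now depend on $A$ and on the bounds in (R1)--(R4).

\step{Step 1. Matching the two boundary components}

Let $Y'$ be another conformal structure on $\partial M$ in which compressible geodesics have length at least $\epsilon$, and suppose that $d_T(Y,Y')\leq\delta$. In this step $\tau$, $J$ and $\DD$ refer to $Y'$. We identify $Y'$ with $Y$ by the Douady--Earle map \cite{DE}. For small $\delta$ it is as $C^1$-close to an isometry as we wish on balls of a given radius.

Put $\theta=\theta_0/10$, fix $\delta_0$ much smaller than $\epsilon$, and choose $R\geq R_0$ with two properties.
\begin{itemize}
\item The operator $\mathcal A$ of averaging over balls of radius $R$ has norm at most $\theta$ on functions on $X$ of mean zero. This is possible by (R2), Cheeger's inequality and the decay of spherical functions.
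\item An isometry of $\HH^2$ that moves some point of $B(z,2)$ by at least $\delta_0/2$ moves all but a proportion $\theta$ of $B(z,R)$ by more than $R_0+1$. For a single isometry this holds for large $R$, since it fixes at most two points at infinity, and the bound is uniform on compact sets of isometries. If $z$ itself is moved very far, then the points moved by at most $R_0+1$ form a convex set far from $z$, and the claim holds as well.
\end{itemize}

Call $z\in X$ \emph{good} if it satisfies the hypothesis of Lemma \ref{lem:good} for the radius $R+1$ and an error much smaller than $\delta_0$. Near a good point, let $\sigma$ be $J$ followed by the projection $X\sqcup\bar X\to X$. We take $\delta$ so small that $\sigma$ too is close to an isometry there. A good point $z$ is \emph{matched} if $\sigma$ moves each point of $B(z,1)$ by at most $\delta_0$. In that case $\sigma$ is $C^1$-close to the identity near $z$. Since $J$ reverses orientation, $Jz$ lies in $\bar X$.

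\begin{lem}\label{lem:match}
If $\DD=o(g)$, then the $1$-neighborhood $N$ of the set of unmatched points has area at most $C(\DD+1)$.
\end{lem}

\begin{proof}
Write $|\cdot|$ for area. Let $N_0$ be the $1$-neighborhood of the points that are not good or have injectivity radius less than $10R$. Markov's inequality and (R1) give $|N_0|\leq C(\DD+1)$. Put $N_1=N\setminus N_0$, and let $S\subset N$ be the set of points within $R$ of $N_1$ that $\sigma$ moves by at least $R_0$.

We claim that $\mathcal A1_S\geq1-\theta$ on $N_1$. Let $z\in N_1$, and suppose that some point of $B(z,R)$ is moved by less than $R_0$. Lift $\sigma$ accordingly. The displacement of the lift on $B(z,R)$ is less than the injectivity radius, so it equals the displacement in $X$. The lift is close to an isometry, and it moves a point of $B(z,2)$ by more than $\delta_0$. The claim now follows from the choice of $R$.

If $|N_1|\leq|N_0|/\theta$ we are done. Otherwise $|S|\leq(1+\theta)|N_1|$, and
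\[
(1-\theta)|N_1|\leq\langle\mathcal A1_S,1_{N_1}\rangle\leq(1+\theta)|N_1|\Big(\theta+\frac{|N_1|}{|X|}\Big).
\]
Hence $|N_1|\geq(1-4\theta)|X|$ and $|S|\geq(1-\theta)|N_1|\geq(1-5\theta)|X|$. The good points that $J$ sends to $X$ are at distance at least $1$ from those it sends to $\bar X$, and the remaining points have area $o(g)$. By (R2), one of the two classes has area $o(g)$. Near the other class $\sigma$ is injective, because $J$ is an involution. This contradicts (R4).
\end{proof}

\step{Step 2. The topology of fillings of bounded volume}

Continue to assume that $\DD=o(g)$, and put $n=\DD+1$. For a matched point $z$, the rays of $z$ and $Jz$, stopped at their common cut point, form an arc from $X$ to $\bar X$. These arcs are disjoint. So for any compact subsurface $P_0$ of matched points, the compactification of $M$ contains a product $P_0\times[0,1]$. Interpolating between $\sigma$ and the identity with a cutoff function, we may assume after an isotopy of $\bar X$ that the ends of this product are $P_0$ and its mirror image.

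Take a fine triangulation of $X$ of bounded geometry, and remove a small neighborhood of the triangles that contain unmatched points. By Lemma \ref{lem:match} the boundary of what remains has length at most $Cn$. By (R2), one component $P_0$ has a complement of area at most $Cn$. If a complementary region is a disk, then it forms a sphere together with its mirror image and the vertical annulus between them. The sphere bounds a ball, as $M$ is irreducible, and the product extends over this ball.

We obtain a product $P\times[0,1]$, where $P$ is a connected essential subsurface. Its complementary regions $U_i$ have total boundary length at most $Cn$, and $\sum|\chi(U_i)|\leq Cn=o(g)$. Each $U_i$ has connected complement, and no two of them are parallel annuli. Put $\kappa=\sum(|\chi(U_i)|+1)$. Applying (R1) to the annuli and (R3) to the other regions, we find for each fixed $\Lambda$ and large $g$ that
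\begin{equation}\label{eq:kappa}
\kappa\leq Cn/\Lambda+C_\Lambda .
\end{equation}

We claim that
\begin{equation}\label{eq:r}
r(M)\leq6\kappa .
\end{equation}
Let $\hat P$ be $P$ with its boundary capped off by disks. Its genus is at least $g-\kappa$. There is a degree one map $(P,\partial P)\to(\hat P,*)$. Composing it with the projection of $P\times[0,1]$ and sending the rest of $M$ to $*$, we get a map $M\to\hat P$ of degree one on $X$. Take $k$ disjoint, non-isotopic compressible curves in $X$. The map kills them, so some complementary region, once capped off, maps to $\hat P$ with nonzero degree. By Kneser's inequality that region has genus at least $g-\kappa$. Its number of boundary curves, plus the total $|\chi|$ of the other regions, is then at most $2\kappa$. Each of the other regions has at most $3|\chi|$ boundary curves, so $2k\leq6\kappa$. The same applies to $\bar X$, which proves \eqref{eq:r}.

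We now construct suitable structures $Y'$, using Lemma \ref{lem:descent} with all $a_\gamma=\epsilon$. First take $\lambda=\xi g$ with $\xi>0$ fixed. Since $\VR\geq-Cg$ on $\KK$, we have $d_T(Y,Y_\lambda)\leq C/\xi$. Lengths therefore change by a bounded factor, and (R1) bounds the number of active curves. By Lemma \ref{lem:descent}(a) and \eqref{eq:defect}, for large $g$,
\[
\VR+\xi g\,d_T(Y,\cdot)\geq-C\xi g\quad\text{on }\KK .
\]
This remains true if $\xi\to0$ slowly enough. For $\lambda=\sqrt\xi\,g$ it then forces $d_T(Y,Y_\lambda)\to0$. At this point $\|\phi\|_1=o(g)$ and $\VR\leq A$, so $\DD=o(g)$ by \eqref{eq:defect}. Hence $r(M)=o(g)$ by \eqref{eq:kappa} and \eqref{eq:r}.

Next use the bound $\VR\geq-Cr(M)$ on $\KK$, and take $\lambda=(A+Cr(M))/\delta$. Then $Y'=Y_\lambda$ is within $\delta$ of $Y$, and $\DD\leq C(1+r(M))=o(g)$. For this $Y'$, \eqref{eq:kappa} and \eqref{eq:r} give
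\[
r(M)\leq C(1+r(M))/\Lambda+6C_\Lambda .
\]
Choosing $\Lambda$ large, we conclude that \emph{$r(M)$ is bounded}. So $n$ is bounded too. By (R3), all the $U_i$ are annuli for large $g$. Their core geodesics $\gamma_i$ have bounded total length.

It follows that $M$ is obtained from the exterior $Q$ of $\bigcup\gamma_i\times\{\frac12\}$ in $X\times[0,1]$ by attaching something along the tori $T_i$. Each $T_i$ is compressible in $M$, so it bounds a solid torus or lies in a ball. In either case it bounds a compact region, necessarily on the side away from $Q$. The $\gamma_i$ are independent in $H_1(X)$ because $P$ is connected. So the planes $H_1(T_i;\mathbb Q)$ are independent in $H_1(Q;\mathbb Q)$, and each attached region kills exactly one line in its plane. Thus $T_i$ does not lie in a ball, and it bounds a solid torus.

We have shown that \emph{$M$ is a surgery along a multicurve of bounded length}. The homology computation also shows that if $\gamma_i$ is compressible, then the new meridian is parallel to $\gamma_i$.

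\step{Step 3. The lower bound}

Compressible geodesics of bounded length are disjoint by (R1), so there are at most $r(M)$ of them. After passing to a subsequence, we have a set $\Gamma_0$ of compressible geodesics in $Y$ whose lengths converge, while the lengths of all other compressible geodesics tend to infinity. We will prove that
\begin{equation}\label{eq:lower}
\VR(M)\geq\sum_{\gamma\in\Gamma_0}E(\ell(\gamma))-o(1).
\end{equation}

Apply Lemma \ref{lem:descent} with $a_\gamma$ equal to the length of $\gamma$ in $Y$ for $\gamma\in\Gamma_0$, and $a_\gamma=\epsilon$ otherwise. Since $\VR$ is bounded below on $\KK$, we have $d_T(Y,Y_\lambda)\leq C/\lambda$. Let $\lambda\to0$ so slowly that in $Y_\lambda$ the curves of $\Gamma_0$ still have disjoint collars of widths tending to infinity, and no other curve is active. It suffices to prove \eqref{eq:lower} at $Y_\lambda$. Let $d_0$ be the distance from $\Gamma_0$.

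For active $\gamma$, the differential $\Theta_\gamma$ differs by $o(1)$ in $L^1$ from the restriction of $dw^2$ to the wide collar. So Lemma \ref{lem:descent}(b) says that, up to $o(1)$ in $L^1$, the differential $\phi$ is a constant multiple of $dw^2$ on each active collar and vanishes elsewhere. The constants are bounded because $|\phi|\leq B$. Every curve of $\Gamma_0$ is active, since otherwise $|\phi|\to0$ along it, contrary to \eqref{eq:nehari}. We also get
\begin{equation}\label{eq:tail}
\lim_{R\to\infty}\ \limsup_{g\to\infty}\int_{d_0\geq R}\big(|\phi|+K\big)\,dA=0 .
\end{equation}

On the collar of $\gamma\in\Gamma_0$ the developing map is single valued and injective. After normalization it converges to an injective map of $A_\ell$ whose Schwarzian derivative in $w$ is constant. Up to a M\"obius transformation this map is $e^{-i\alpha w}$. So each collar converges to the round annulus $W$ of Lemma \ref{lem:model}. We compare the three terms in the second formula of Lemma \ref{lem:formula} with the corresponding terms for the model.

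The term $\|\phi\|_2^2$ converges to the sum of the model terms, by \eqref{eq:tail}.

By Lemma \ref{lem:kernel}, limiting horoballs $\{b_z>0\}$ based outside $W$ do not enter the slab. So on the slab $\max(h,0)$ converges to its value in the model, and a point where the model has $h<0$ eventually has $h<0$. Distinct lifts of the collars are disjoint, and disjoint round annuli have slabs with disjoint interiors. Hence compact parts of the slabs eventually embed disjointly in $M$. Therefore $\liminf\vol\{h<0\}$ is at least the sum of the model volumes.

The horoballs $\{b_z\geq0\}$ based in $W$ lie in the interior of the slab, because $\rho_W$ is strictly larger than the metric of either round disk that contains $W$ and is bounded by a circle of $\partial W$. It follows that $\tau_-$ converges pointwise and boundedly to its value in the model. To control the region $F=\{d_0\geq R\}$ we use \eqref{eq:local}. Given $R'$, the points of $\mathcal O_F$ with a foot in $\{d_0\geq R'\}$ have volume at most $C\int_{d_0\geq R'}K$. Any other point $p$ of $\mathcal O_F$ eventually lies in a compact subset of the open slab that depends only on $R'$. By Lemma \ref{lem:kernel}, all $z$ with $b_z(p)\geq0$ then lie in a fixed compact part of $W$. So there are no such $p$ when $R$ and $g$ are large. By \eqref{eq:tail}, $\int_F\tau_-$ tends to zero as $g\to\infty$ and then $R\to\infty$. The middle term therefore converges to the sum of the model terms, and \eqref{eq:lower} follows.

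\step{Step 4. The upper bound}

Let $\Gamma$ be the set of primitive closed geodesics of $X$ shorter than $2\pi$. We will prove that
\begin{equation}\label{eq:upper}
\VR(M_\Gamma)\leq2\sum_{\gamma\in\Gamma}E(\ell(\gamma))+o(1).
\end{equation}
We may assume $\Gamma\neq\emptyset$. By uniqueness, $M_\Gamma$ has an isometric reflection that exchanges $X$ and $\bar X$. Its fixed set is a totally geodesic surface $Z$ of genus $g-|\Gamma|$. The cover associated with $\pi_1Z$ is Fuchsian, and $X\setminus\Gamma$ lifts to its boundary. This embeds $X\setminus\Gamma$ conformally in $Z$ as the complement of $2|\Gamma|$ disks.

The corresponding component of $\Omega$ lies in a round disk $D$ bounded by a lift of $Z$. On this component $u=\log(\rho/\rho_D)$ is nonnegative, and $\Delta u=1-e^{-2u}$. Harnack's inequality gives $|\nabla u|\leq Cu$. The function $u$ descends to $X\setminus\Gamma$. Each of the removed disks has area at most its perimeter, which is less than $2\pi$. So
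\[
\int_{X\setminus\Gamma}(1-e^{-2u})\,dA=\area(X)-\area_Z(X\setminus\Gamma)\leq8\pi|\Gamma|\leq C .
\]
If $u$ were large at a point, it would exceed $1$ on a set of large area. Hence $u\leq C$ and $\int u\leq C$.

Let $d_0$ be the distance from $\Gamma$. Testing the equation against a cutoff function gives
\[
\int_{d_0\geq k+1}u\leq C\int_{k\leq d_0\leq k+1}u .
\]
Choosing the best $k<R$, we obtain $\int_{d_0\geq R}u\leq C/R$ for large $g$. In particular $u$ is uniformly small far from $\Gamma$. There the ray of $z$ is close to the ray defined by $\rho_D$, and it crosses $Z$ at a time $O(u(z))$. By symmetry a point of $Z$ has at least two feet, so $\tau\leq Cu$. The first integrand of Lemma \ref{lem:formula} equals
\[
\frac\tau2+\frac{\sinh2\tau}4-\frac{|\phi|^2}2e^{2\tau},
\]
so the region $\{d_0\geq R\}$ contributes at most $C/R$.

Near $\gamma\in\Gamma$ the normalized developing maps converge to an injective map $f$ of $A_\ell$. Since $u$ and $\nabla u$ are bounded, the disks belonging to the two sides of $\gamma$ converge to disks $D_1$ and $D_2$ containing $f(A_\ell)$. The image of $f$ has finite spherical area, so $\rho$ tends to infinity, relative to the spherical metric, at both ends. As $u$ is bounded, $f$ tends to $\partial D_i$ at the $i$-th end. So $f$ maps properly onto $D_1\cap D_2$, which must be a round annulus.

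The reflections in the two lifts of $Z$ converge as well. Thus every horoball of the model is a limit of horoballs of $M_\Gamma$. It follows that $\tau$ is locally bounded above, and that $\limsup\tau$ is at most the model value. The integrand increases with $\tau$ up to that value, because $j\geq0$ there. Fatou's lemma and Lemma \ref{lem:model} give \eqref{eq:upper}.

\step{Step 5. The case of equality}

Suppose now that $\VR(M)\leq\VR(M_\Gamma)$. The function $E$ is increasing and vanishes at $2\pi$, and by (R1) no length is close to $2\pi$. Comparing \eqref{eq:lower} with \eqref{eq:upper}, we find that $\Gamma_0$ consists exactly of the two copies of $\Gamma$, and that $\VR(M)=E_0+o(1)$, where $E_0=2\sum_\Gamma E(\ell(\gamma))$. We will show that $M=M_\Gamma$ for large $g$.

Fix a sequence $\lambda_0\to0$ as in Step 3. Choose $\xi\to0$ with $\VR(Y_{\lambda_0})\geq E_0-\xi$ and $\VR(M)\leq E_0+\xi$. Put $\lambda=\max(2\lambda_0,\sqrt\xi)$ and $Y'=Y_\lambda$. By minimality,
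\[
E_0-\xi-\lambda_0\,d_T(Y,Y')\leq\VR(Y')\leq E_0+\xi-\lambda\,d_T(Y,Y'),
\]
so $d_T(Y,Y')\to0$. Step 3 applies to $Y'$ as well, and \eqref{eq:defect} shows that its defect is bounded. By Lemma \ref{lem:match}, the unmatched points are covered by a bounded number of unit balls.

We claim that they stay within a bounded distance of $\Gamma$. Let $z\in X$ be points whose distance from $\Gamma$ tends to infinity. By (R1) the pointed surfaces $(X,z)$ converge to a plane or an annulus. Outside a compact part of this limit, every point is eventually matched. So its universal cover contains a half-plane $\mathcal H$ of such points.

By \eqref{eq:tail}, $\phi\to0$ near $z$ and near its mirror image. The developing map at $z$ therefore converges to a M\"obius map onto a round disk, and so does the developing map of $\bar X$ that is paired with it along $\mathcal H$. The planes spanned by these two disks stay a bounded distance apart along a half-plane, so they coincide. Thus the disks are complementary. By Lemma \ref{lem:kernel}, $\tau\to0$ locally uniformly, so $z$ is eventually good, and a lift of $\sigma$ converges to an isometry of $\HH^2$. This isometry has bounded displacement on $\mathcal H$, so it is the identity. Hence $z$ is eventually matched, which proves the claim.

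In Step 2 we may now take $P$ to be the complement of collars of bounded width about $\Gamma$. This shows that $M$ is a surgery along $\Gamma$. All curves of $\Gamma$ are compressible, so the new meridians are parallel to them, and $M=M_\Gamma$.

\medskip\noindent\textbf{Proof of Theorem \ref{thm:main}:} By Lemma \ref{lem:random} it is enough to rule out typical sequences of counterexamples. For (3) this is Step 2. By \eqref{eq:upper}, $\VR(M_\Gamma)$ is bounded above. So Steps 2 and 3 apply to $M_\Gamma$, which gives (2). They apply also to every filling of no greater volume, and then Step 5 gives (1). \qed

\begin{remark}
Some hypothesis like (R4) is necessary. If $X$ has an anticonformal involution with fixed curves, then it bounds a Schottky manifold whose convex core is a surface, and this manifold has negative renormalized volume \cite{VP}. The Fuchsian filling of $X\sqcup\bar X$ is then not minimal, however large the systole may be.
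\end{remark}

Our use of compactness gives no explicit bound on the genus. We also computed the contribution of only one surgery slope. The torus of Section \ref{sec:back} suggests a value for the others.

\begin{que}
Does a surgery whose new meridian is $p$ times the level curve plus $q$ times the old meridian contribute, in the large genus limit,
\[
\frac{\pi\ell}2\Big(1-\frac{4\pi^2}{p^2\ell^2+4\pi^2q^2}\Big)\,?
\]
\end{que}

Together with Theorem \ref{thm:main}(3), a positive answer would determine the volumes of all fillings of bounded renormalized volume. Finally, the proof uses the mirror image in an essential way, which leaves the following problem.

\begin{que}
What is the order of growth of the least renormalized volume of a filling of a single random surface $X$, when all topologies are allowed?
\end{que}

\end{document}
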